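# The pro-$p$ birational section conjecture over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a totally real number field, $X$ a smooth proper curve over $K$, and $p\ge 5$ a prime number. We prove that every section over $G_K$ of the geometrically pro-$p$ Galois group of $K(X)$ comes from a unique $K$-rational point of $X$. No condition is imposed on the curve, or on the local behaviour of the section. More generally, we prove that a regular extension $F/K$ has a unique $K$-rational place as soon as $F\overline K$ has no cyclic extension of degree $p$. The main tool is a family of Prym varieties with pro-$p$ monodromy and potentially good reduction away from $p$.

**Contents**

§0. Introduction/Main results
§1. The local theory
§2. A family of Prym varieties
§3. Proof of Theorem 2
§4. Proof of Theorem 1 and Corollary 3
§5. Appendix. Modularity by approximation

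## §0. Introduction/Main results

Let $K$ be a field of characteristic $0$ with absolute Galois group $G_K=\mathrm{Gal}(\overline K/K)$, and $X$ a smooth, proper, geometrically connected curve over $K$. For a prime number $p$, write $\Omega_X$ for the maximal pro-$p$ extension of $\overline K(X)$, and set $G_X^{(p)}=\mathrm{Gal}(\Omega_X/K(X))$. A continuous section of $G_X^{(p)}\to G_K$ is called *geometric* if its image lies in a decomposition group above a point of $X(K)$.

The same definition applies to the absolute Galois group of $K(X)$. Grothendieck's birational section conjecture predicts that all sections of this larger group are geometric when $K$ is a number field. The analogue over $p$-adic fields was proved by Koenigsmann, and Pop showed that the pro-$p$ quotient suffices there (cf. [Koenigsmann], [Pop1]).

**Koenigsmann–Pop Theorem.** *If $K$ is a finite extension of $\mathbb Q_p(\mu_p)$, then every section of $G_X^{(p)}\to G_K$ is geometric.*

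Over a number field, a section of the absolute Galois group therefore yields a point of $X$ over every completion. A section of $G_X^{(p)}$ carries much less information. It yields points at the primes above $p$, but at the other primes it yields only valuations, whose residue fields may be transcendental. Moreover, the pro-$p$ section conjecture for the fundamental group of $X$ itself is false over number fields (cf. [Hoshi1]). One is led to ask:

*Does a single prime number $p$ suffice to detect the rational points of a curve over a number field from the Galois group of its function field?*

We answer this for totally real fields and all $p\geq 5$.

**Theorem 1.** *Let $K$ be a totally real number field and $p\ge5$. Then every section of $G_X^{(p)}\to G_K$ is geometric, and lies above a unique point of $X(K)$.*

Say that a field extension $F/K$ satisfies **condition $(\ast_p)$** if $K$ is algebraically closed in $F$ and $F\overline K$ has no cyclic extension of degree $p$. The fixed field of a section is an example. Theorem 1 is deduced from the following.

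**Theorem 2.** *Let $K$ be a totally real number field, $p\ge5$, and $F/K$ an extension satisfying $(\ast_p)$. Then $F$ has a unique $K$-rational place.*

**Corollary 3.** *Let $K$ and $p$ be as in Theorem 1.*

*(i) Let $X$ be a proper, geometrically integral $K$-variety of any dimension, and define $G_X^{(p)}$ as above. If $G_X^{(p)}\to G_K$ has a section, then $X(K)\neq\emptyset$.*

*(ii) Theorem 1 remains true if $\Omega_X$ is replaced by any Galois extension of $K(X)$ which contains $\overline K$ and has no cyclic extension of degree $p$. This includes the algebraic closure, and the maximal prosolvable extension of $\overline K(X)$.*

To prove Theorem 2, we attach to each suitable $f\in F$ a two-dimensional $p$-adic representation of $G_K$, and show that it comes from an abelian variety. The pro-$p$ setting causes three difficulties.

First, we need a local system of Hodge–Tate weights $\{0,1\}$ on an open subset of $\mathbb P^1$ whose geometric monodromy is pro-$p$ and whose local monodromy is finite. The last condition ensures that the representation is finitely ramified. The Prym varieties of §2 provide such a local system.

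Second, the resulting representation is not ordinary, and its reduction is reducible over $K(\mu_p)$. We prove its potential modularity by approximating it with fibres of the same family (cf. Theorem 5.1).

Third, we have no local points away from $p$, and so no a priori bound on the field of Frobenius traces. A class group argument shows that $f$ has a rational residue at enough primes to determine this field (cf. Proposition 1.3). The abelian variety can then be compared with a fibre over a $p$-adic completion of $K$ (cf. Proposition 2.3), which forces the $p$-adic value of $f$ to be algebraic.

We do not treat $p=2,3$, nor fields with a complex prime. The bound $p\ge5$ is needed in Proposition 2.1, and total reality in Proposition 3.4.

**Questions.** 1) Does Theorem 2 hold for every number field?

2) Does Theorem 1 hold for a quotient of $G_X^{(p)}$ whose geometric part has bounded derived length?

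**Relation to other works.**

- Hoshi studied pro-$\mathcal C$ birational sections, and gave criteria for their geometricity over $\mathbb Q$ and imaginary quadratic fields (cf. [Hoshi2]). The closest result to ours is [Steklov], which builds on [Hoshi2] and [Stix]. It shows that a section of the full absolute Galois group over $\mathbb Q$ is geometric if, for some $\ell\ge5$, the associated Legendre representation is residually reducible, or irreducible and finitely ramified. Other results assume finiteness of Mordell–Weil and Shafarevich–Tate groups (cf. [Stoll]), or a stronger lifting property of the section (cf. [Bresciani]).

- The use of modularity to produce an abelian variety from a section goes back to [Helm-Voloch] and [Patrikis-Voloch-Zarhin]. Compact hypergeometric families are combined with potential modularity in [Alpöge], in order to bound heights. The exponents of our family form one of the standard quadruples in the theory of Hodge cycles on Fermat surfaces (cf. [Aoki-Shioda]).

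- The method of §5 is Thorne's (cf. [Thorne]). His main theorem concerns ordinary representations, so we prove the variant that we need. Our case is simpler than his, as the residual representation is irreducible.

**Notations.**

- For a field $k$, $G_k(p)$ is the maximal pro-$p$ quotient of $G_k$, $\epsilon$ is the $p$-adic cyclotomic character, and $\chi_a$ is the character of $k(\sqrt a)/k$.
- A place of an extension of $k$ is a *$k$-place* if it is the identity on $k$. It is *$k$-rational* if, moreover, its finite values lie in $k$.
- For a nonarchimedean prime $w$ of a number field $L$, we write $L_w$, $L_w^h$, $\mathbb F_w$ and $\mathrm{Frob}_w$ for the completion, a henselisation, the residue field and an arithmetic Frobenius element.
- We fix a primitive $p$-th root of unity $\zeta$, and set $M=\mathbb Q(\zeta)$, $M_p=M\otimes\mathbb Q_p=\mathbb Q_p(\zeta)$, and $\lambda=\zeta-1$.
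- A representation is *strongly irreducible* if its restriction to every open subgroup is absolutely irreducible. It is *modular* if it is attached to a Hilbert cusp form of parallel weight $2$.
- A representation *occurs in* an abelian variety $B$ if it is a direct summand of $V_pB\otimes\overline{\mathbb Q}_p$. Over a number field, a strongly irreducible representation occurs in some abelian variety as soon as its restriction to an open subgroup does (take a Weil restriction).

## §1. The local theory

In this section $K$ is any number field, $p$ is odd, and $F/K$ satisfies $(\ast_p)$. For every algebraic extension $k/K$ one has $\mathrm{Gal}(F\overline K/Fk)=G_k$, and
$$G_{Fk}(p)\xrightarrow{\ \sim\ }G_k(p).\tag{1.1}$$
If $\zeta\in k$, Kummer theory gives $k^\times/k^{\times p}\xrightarrow{\sim}(Fk)^\times/(Fk)^{\times p}$. We write $\kappa$ for the inverse map.

### 1.1. Primes above $p$

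**Proposition 1.1.** *(i) Let $L/K$ be finite, and $v\mid p$ a prime of $L$ with $\zeta\in L_v$. Then there is a unique $L_v^h$-place $\mathrm{ev}_v:FL_v^h\to L_v\cup\{\infty\}$.*

*(ii) If $FL$ has an $L$-rational place for some finite extension $L/K$, then $F$ has a unique $K$-rational place.*

*Proof.* (i) The field $k=L_v^h$ is $p$-adically closed. For a regular extension $k'/k$, consider those sections of the map between the maximal elementary abelian $p$-quotients of $G_{k'}$ and $G_k$ which lift to the $\mathbb Z/p$-metabelian quotients. Pop's theorem states the following (cf. [Pop1], [Pop2], Theorem B of each). Every $p$-adic valuation of $k'$ of the same $p$-adic rank as $v$ extends $v$, and has such a section in its decomposition group. Conversely, every such section lies above exactly one such valuation.

For $k'=Fk$ there is exactly one such section, by (1.1). Hence there is exactly one such valuation $\tilde v$. These valuations correspond bijectively to the $k$-places with values in $L_v$. Indeed, a place gives a valuation by composition with $v$, and is recovered by sending $h$ to the limit of elements $c_n\in k$ with $\tilde v(h-c_n)\ge\tilde v(p^n)$, when these exist.

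(ii) An $L$-rational place of $FL$ extends uniquely to a $\overline K$-rational place of $F\overline K$, and the extension is $G_L$-equivariant. By (i), applied to large $L$, there is at most one $\overline K$-rational place of $F\overline K$ which is equivariant under an open subgroup of $G_K$. This place equals its $G_K$-conjugates, so it is $G_K$-equivariant and restricts to a $K$-rational place of $F$. Uniqueness follows in the same way. ∎

### 1.2. Primes away from $p$

**Proposition 1.2.** *Let $L/K$ be finite with $\zeta\in L$, let $w\nmid p$ be a prime of $L$, and set $k=L_w^h$. Then $w$ extends to a $p$-henselian valuation $\tilde w$ of $Fk$ with the following properties.*

*(i) The isomorphism (1.1) identifies the inertia groups of $\tilde w$ and $w$.*

*(ii) The residue field of $\tilde w$ contains no extension of $\mathbb F_w$ of degree $p$.*

*(iii) If $h\in(Fk)^\times$, $c\in k^\times$, and $\tilde w(h)=\tilde w(c)$, then $w(\kappa(h))\equiv w(c)\bmod p$.*

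*Proof.* The group $G_{Fk}(p)\simeq\mathbb Z_p(1)\rtimes\mathbb Z_p$ is not procyclic, and has a nontrivial abelian closed normal subgroup. By the main theorem of [Engler-Koenigsmann], any field containing $\zeta$ with this property has a $p$-henselian valuation $\tilde w$ whose value group is not $p$-divisible.

The restriction of $\tilde w$ to $k$ is $p$-henselian by (1.1). It is nontrivial, as $(Fk)^\times=k^\times(Fk)^{\times p}$. A field with two independent $p$-henselian valuations is $p$-closed, so this restriction is $w$.

It follows that the value of a uniformiser $\varpi$ of $k$ generates the value group modulo $p$, which is of order $p$. This gives (iii). The inertia group of $\tilde w$ is contained in that of $w$, which is $\mathbb Z_p(1)$, and it acts nontrivially on $\varpi^{1/p}$. This gives (i). Finally, a unit of $k$ which is not a $p$-th power is not a $p$-th power in $Fk$. As $\tilde w$ is $p$-henselian, neither is its residue. This gives (ii). ∎

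We fix one such $\tilde w$ for each pair $(L,w)$. We say that $f\in F$ is *rational at $w$* if its residue at $\tilde w$ lies in $\mathbb P^1(\mathbb F_w)$. The next result replaces Chebotarev's density theorem for such primes.

**Proposition 1.3.** *Let $f\in F$, let $L/K$ be finite with $\zeta\in L$, and let $S$ be a finite set of prime numbers. Let $N/L$ be a finite Galois $p$-extension, and $1\ne g\in\mathrm{Gal}(N/L)$. Then there exist a finite extension $L'/L$ and a prime $w$ of $L'$, not above $S$ and unramified in $NL'$, such that $f$ is rational at $w$ and the image of $\mathrm{Frob}_w$ generates $\langle g\rangle$.*

*Proof.* Enlarge $S$ to contain $p$ and the residue characteristics of the primes ramified in $N/L$. Choose a finite extension $L'$ of $N^{\langle g\rangle}$, linearly disjoint from $N$, such that all primes above $S$ split completely in $NL'/L'$. Then $NL'/L'$ is unramified with group $\langle g\rangle$. Its subextension of degree $p$ defines a surjection $\chi:\mathrm{Cl}(L')\to\mathbb Z/p$. The primes $w$ with $\chi(w)\ne0$ are those whose Frobenius generates $\langle g\rangle$, and none of them lies above $S$.

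Suppose that $f$ is rational at none of these primes. Pick one of them, $w_0$, and generators $a,b$ of the ideal $w_0$. If $\chi(w)\neq0$, then $f$ has a finite residue at $\tilde w$, which is linearly independent of $1$ over $\mathbb F_w$. Hence
$$\tilde w(af+b)=\min(\tilde w(a),\tilde w(b)).$$
Let $c\in L'^\times$ represent $\kappa(af+b)$. By Proposition 1.2(iii),
$$0=\chi((c))=\sum_w w(c)\chi(w)=\chi(w_0),$$
a contradiction. ∎

## §2. A family of Prym varieties

From now on $p\ge5$.

### 2.1. Monodromy and reduction

Let $k$ be a field of characteristic $\neq 2,p$, and $\alpha\in k\setminus\{0,1\}$. Let $C_\alpha$ be the smooth proper curve
$$y^p=g(u^2),\qquad g(x)=x(x-\alpha)(x-1)^{-4}.$$
The function $g(u^2)$ has order $2$ at $u=0$, order $1$ at $\pm\sqrt\alpha$, order $-4$ at $\pm1$, and order $4$ at $\infty$. Thus $C_\alpha$ has genus $2(p-1)$.

Let $\iota(u,y)=(-u,y)$, and let $P_\alpha$ be the image of $1-\iota$ on the Jacobian $J_\alpha$ of $C_\alpha$. The $P_\alpha$ form a polarised abelian scheme over $\mathbb Z[1/2p][\alpha,1/\alpha(\alpha-1)]$. After adjoining $\zeta$, the ring $\mathbb Z[\zeta]$ acts through $y\mapsto\zeta y$, and the Rosati involution induces complex conjugation on it. We regard $W_\alpha=V_pP_\alpha$ as an $M_p$-vector space.

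**Proposition 2.1.** *Assume $\zeta\in k$.*

*(i) $W_\alpha$ has dimension $2$. In characteristic $0$, each nontrivial character of $\mu_p$ occurs once in $\mathrm{Lie}\,P_\alpha$.*

*(ii) As a $G_k$-module, $P_\alpha[\lambda]\simeq 1\oplus\chi_\alpha$. In particular, $G_k$ acts on $W_\alpha$ through a pro-$p$ group if $\alpha$ is a square.*

*(iii) $P_\alpha$ has potentially good reduction at every valuation of $k$ of residue characteristic $\ne p$.*

*(iv) In characteristic $0$, the geometric monodromy group of the family is infinite.*

*Proof.* (i) The quotient $C_\alpha/\iota$ is $y^p=g(x)$, with exponents $1,1,-4,2$. Write $\{\cdot\}$ for the fractional part, and let $\vartheta\in\frac1p\mathbb Z\setminus\mathbb Z$. By the Chevalley–Weil formula for both curves, the multiplicities are
$$\big(\{2\vartheta\}+2\{\vartheta\}+2\{-4\vartheta\}+\{4\vartheta\}\big)-\big(2\{\vartheta\}+\{-4\vartheta\}+\{2\vartheta\}\big)=1.$$

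(ii) The group $J_\alpha[\lambda]$ is the space of $\mathbb F_p$-divisors of degree $0$ supported on the six ramification points, modulo $\mathrm{div}(y)$. Its $\iota$-anti-invariant part has basis $[1]-[-1]$, $[\sqrt\alpha]-[-\sqrt\alpha]$.

(iii) The stack of admissible $\mu_p$-covers is proper over $\mathbb Z[1/p]$ (cf. [Abramovich-Corti-Vistoli]). So, after a finite extension, $C_\alpha$ specialises to an admissible cover of a stable six-pointed tree of lines. Each node of the tree corresponds to the set of branch points in some disc $D$ of the affine $u$-line. The cover is totally ramified at the node unless the sum of the orders of $g(u^2)$ in $D$ is divisible by $p$.

The discs $D$ and $-D$ are equal or disjoint. In the first case the sum is one of $2,4,-4,-6,-8$. In the second it is one of $1,-3,-4$. Thus the cover is totally ramified at every node, and the special fibre is of compact type.

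(iv) Up to duality, our local system is $H^1(\mathbb P^1\setminus\{0,\alpha,1,\infty\},\mathcal L)$, where $\mathcal L$ has rank one and local monodromies $-\zeta,\zeta,\zeta^{-4},-\zeta^2$. As none of these is $1$, this Gauss hypergeometric system is irreducible. If its monodromy were finite, its Hodge filtration would be flat. By (i), this would give a subsystem of rank one. ∎

### 2.2. Supercuspidal fibres

Let $k$ be a finite extension of $M_p$. We call $\alpha\in k\setminus\{0,1\}$ *supercuspidal* if $P_\alpha$ has potentially good reduction and the two-dimensional Weil–Deligne representation attached to $W_\alpha$ is absolutely irreducible.

**Proposition 2.2.** *Assume that the residue field of $k$ has more than $100$ elements. Then $k$ has a nonempty open subset consisting of supercuspidal squares. For any supercuspidal square $\alpha$, the representation $W_\alpha$ of $G_k$ is strongly irreducible.*

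*Proof.* The zeros $x_\pm$ of $g'/g$ are the roots of $2x^2-(3\alpha-2)x-\alpha$. This polynomial has discriminant $\Delta=9\alpha^2-4\alpha+4$, and its values at $0,\alpha,1$ are $-\alpha$, $-\alpha(\alpha-1)$, $-4(\alpha-1)$.

The polynomial $9s^4-4s^2+4$ is separable modulo $p$. By Weil's bound, there is a residue disc in $\mathcal O_k$ on which $\alpha$ is a square, $\alpha(\alpha-1)\Delta$ is a unit, and $\Delta$ is not a square. We take $\alpha$ in this disc.

*Step 1. The stable reduction.* (Compare [Coleman-McCallum] for three branch points.) The four points $b=\pm\sqrt{x_\pm}$ lie in the maximal unramified extension $k^{\rm ur}$. Their residues are distinct from each other and from those of the branch points. At each of them,
$$g((b+z)^2)=g(b^2)(1+h_bz^2+\cdots),$$
with integral coefficients and $h_b$ a unit. Let $\varrho^2=\lambda^p$, and substitute
$$u=b+\varrho X,\qquad y=g(b^2)^{1/p}(1+\lambda Y).$$
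The equation of $C_\alpha$ reduces to $Y^p-Y=\overline h_bX^2$, a curve $\Gamma_b$ of genus $(p-1)/2$.

The four genera add up to the genus of $C_\alpha$. Hence $J_\alpha$ has potentially good reduction, with special fibre $\prod_b\mathrm{Jac}\,\Gamma_b$. As $\iota$ exchanges $\Gamma_b$ and $\Gamma_{-b}$, the special fibre of $P_\alpha$ is isogenous to a product of two factors indexed by $x_\pm$. Each has complex multiplication by $M$.

Accordingly, the Weil–Deligne representation is a sum of two lines, which the Weil group permutes as it permutes $x_\pm$. Since $\Delta$ is not a square, a Frobenius element exchanges them. By the formula for $y$, the group $G_{k^{\rm ur}(\varrho)}$ acts on $\Gamma_b$ by deck transformations, through the Kummer character of $g(b^2)$. So it acts on the two lines by distinct characters, provided that
$$R(\alpha)=g(x_+)/g(x_-)\notin(k^{\rm ur})^{\times p}.\tag{2.1}$$
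Thus (2.1), which is an open condition, implies that $\alpha$ is supercuspidal.

*Step 2. Condition (2.1) can be met.* Since $g'(x_\pm)=0$, one has $R(\alpha+z)=R(\alpha)(1+\beta z+\cdots)$ with integral coefficients, where
$$\beta=\frac1{\alpha-x_+}-\frac1{\alpha-x_-}$$
is a unit. Take for $z$ a uniformiser of $k$. Then $R(\alpha+z)/R(\alpha)-1$ is a uniformiser of $k^{\rm ur}$, so the ratio is not a $p$-th power. Hence $\alpha$ or $\alpha+z$ satisfies (2.1).

*Step 3. Strong irreducibility.* For a supercuspidal square, $W_\alpha$ is absolutely irreducible. It is not induced from a subgroup of index $2$, as its image is pro-$p$. It is not scalar on an open subgroup, as its Hodge–Tate weights are distinct by Proposition 2.1(i). The assertion follows from Clifford's theorem. ∎

The isogeny theorem fails in general over $p$-adic fields. It does hold for these fibres.

**Proposition 2.3.** *Let $\alpha\in k$ be supercuspidal. Let $B/k$ be an abelian variety with an action of $M$ up to isogeny, such that $V_pB\simeq W_\alpha^{\,n}$ as $M_p[G_k]$-modules. Then there is an $M$-linear isogeny $P_\alpha^n\to B$ over $\overline k$.*

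*Proof.* Set $A=P_\alpha$. By Grothendieck's $p$-adic criterion, $B$ also has potentially good reduction. Choose a finite Galois extension $k_1/k$ over which both have good reduction. Write $\overline A,\overline B$ for the special fibres and $D_A,D_B$ for their covariant rational Dieudonné modules. The group $G=\mathrm{Gal}(k_1/k)$ acts semilinearly on these. Set
$$\mathcal H=\big(\mathrm{Hom}_M(\overline A,\overline B)\otimes\mathbb Q\big)^G.$$
By Tate's theorem over finite fields (cf. [Waterhouse-Milne]), $\mathcal H\otimes\mathbb Q_p=\mathrm{Hom}_{M,\varphi,G}(D_A,D_B)$.

Supercuspidality gives $\mathrm{End}_{M,\varphi,G}(D_A)=M_p$, and by assumption $D_B\simeq D_A^n$. So the injection
$$\mathrm{Hom}_{M_p[G_k]}(V_pA,V_pB)\hookrightarrow\mathcal H\otimes\mathbb Q_p$$
is a map between spaces of dimension $n$, hence is bijective. By Tate's full faithfulness theorem for $p$-divisible groups, a nonzero multiple of each element of $\mathcal H$ therefore lifts to the $p$-divisible groups over $\mathcal O_{k_1}$. By the Serre–Tate theorem and algebraisation, it lifts to a homomorphism $A_{k_1}\to B_{k_1}$. An $M$-basis of $\mathcal H$ gives the desired isogeny. ∎

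### 2.3. Descent to a totally real field

Let $K$ be a totally real number field satisfying the following condition.

(†) $\zeta+\zeta^{-1}\in K$, and for every $v\mid p$ one has $\zeta\in K_v$ and $|\mathbb F_v|>100$.

Every totally real number field has a finite totally real extension satisfying (†). Set $K'=K(\zeta)$, a CM quadratic extension of $K$. By weak approximation, choose $\delta\in K'^\times$ which is a square at all primes above $p$, and such that $d=\delta\overline\delta$ is not a square in $K'$. Set $K_0=K'(\sqrt\delta,\sqrt{\overline\delta})$. The primes above $p$ split completely in $K_0/K$.

Let $U\subset\mathbb A^1_K$ be defined by $dt^2\neq0,1$, and set $A_t=P_{dt^2}$. Write $\mathcal W$ for the $M_p$-linear representation of $\pi_1(U_{K'})$ on the Tate module of this family. By Proposition 2.1(ii), its reduction is $1\oplus\chi_d$, and $\pi_1(U_{K_0})$ has pro-$p$ image.

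**Proposition 2.4.** *One has $\det\mathcal W=\epsilon\psi$ with $\psi^{2p}=1$. Further, there exist a finite extension $E/M_p$, with ring of integers $\mathcal O$, and a representation $\mathcal V:\pi_1(U)\to\mathrm{GL}_2(\mathcal O)$ with the following properties.*

*(i) On $\pi_1(U_{K'})$, one has $\mathcal V\simeq\mathcal W\otimes\theta$ over $E$, for a character $\theta$ with $\theta^{2p}=1$.*

*(ii) $\det\mathcal V=\epsilon\chi_d$.*

*(iii) The reduction of $\mathcal V$ is $\mathrm{Ind}_{K'}^K\chi_\delta$, which is absolutely irreducible. In particular, the geometric monodromy group of $\mathcal V$ is pro-$p$.*

*Proof.* Define $\psi=\epsilon^{-1}\det\mathcal W$. It has finite order on the geometric fundamental group, which is generated by inertia groups (cf. Proposition 2.1(iii)). Its specialisation at a point of $U(K')$ has all Hodge–Tate weights $0$, hence has finite order. So $\psi$ has finite order. As $\psi\equiv\chi_d\bmod\lambda$, we get $\psi=\chi_d\psi_0$ with $\psi_0^p=1$.

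Let $c\in\pi_1(U)$ be the involution given by a real point, and write $g^c=cgc$. The element $c$ acts conjugate-linearly on $\mathcal W$, and $\epsilon(c)=-1$. The Weil pairing is the trace of a skew-Hermitian form $h$, linear in the first variable, which satisfies
$$h(gx,gy)=\epsilon(g)h(x,y)\quad(g\in\pi_1(U_{K'})),\qquad h(cx,cy)=h(y,x).$$
Hence $h(x,cy)$ is a nondegenerate symmetric bilinear form. Write it as $x\wedge Jy$, where $J\in\mathrm{GL}(\mathcal W)$. Symmetry means that $\mathrm{tr}\,J=0$. After rescaling over a finite extension $E$, we have $J^2=1$ and $\det J=-1$.

The identity $h(gx,cg^cy)=\epsilon(g)h(x,cy)$ gives
$$J\mathcal W(g^c)J^{-1}=\psi(g)^{-1}\mathcal W(g).$$
Taking determinants, $\psi(g^c)=\psi(g)^{-1}$. Set $\theta=\chi_\delta\psi_0^{-1/2}$, with the square root taken in $\mu_p$. Then $\theta(g^c)=\psi(g)\theta(g)$. Therefore $\mathcal W\otimes\theta$ extends to $\pi_1(U)$ by $c\mapsto J$. Choosing a stable lattice gives $\mathcal V$ and (i).

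Assertion (ii) holds on $\pi_1(U_{K'})$, and it holds at $c$ because $d$ is totally positive. Over $K'$ the residual characters are $\chi_\delta$ and $\chi_{\overline\delta}$. They are distinct and exchanged by $c$, which gives (iii). ∎

## §3. Proof of Theorem 2

By Proposition 1.1(ii), we may enlarge $K$ and assume (†). It then suffices to find a $K_0$-rational place of $FK_0$. We use the notations of 2.3.

### 3.1. The representations attached to elements of $F$

For each prime $v\mid p$ of $K$, choose a nonempty open set $\mathcal U_v\subset U(K_v)$ on which $dt^2$ is supercuspidal. This is possible by Proposition 2.2, as $d$ is a square in $K_v$.

There are finitely many nontrivial quadratic characters of $G_{K_0}$ unramified outside $p$. Choose a finite set $\Sigma$ of primes of $K_0$, prime to $6pd$, such that each of these characters is nontrivial on $\mathrm{Frob}_w$ for some $w\in\Sigma$.

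We call $f\in F\setminus K$ *suitable* if $\mathrm{ev}_v(f)\in\mathcal U_v$ for every $v\mid p$, and the residue of $f$ at $\tilde w$ lies in $U(\mathbb F_w)$ for every $w\in\Sigma$.

**Lemma 3.1.** *Let $f_0\in F\setminus K$. For some $c\in K$, the element $f_1=(f_0-c)^{-1}$ has the following property. There is a nonempty subset of $K\times K^\times$, open for the topology defined by finitely many primes, such that $a+bf_1$ is suitable for all $(a,b)$ in it.*

*Proof.* Consider the finitely many valuations $\tilde v$ ($v\mid p$) and $\tilde w$ ($w\in\Sigma$). For each of them, there is at most one $c\in K$ such that the value of $f_0-c$ exceeds that of every element of $K^\times$. Take any other $c$. Then take $a$ in $\mathcal U_v$ at each $v$ and with residue in $U$ at each $w$, and take $b$ sufficiently small at all these primes. ∎

Fix a suitable $f$, regarded as a point of $U(F)$. As the geometric monodromy groups are pro-$p$, condition $(\ast_p)$ shows that $G_{F\overline K}$ acts trivially on the fibres of $\mathcal V$ and $\mathcal W$ at $f$. We obtain representations
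$$\rho_f:G_K\to\mathrm{GL}_2(\mathcal O),\qquad \mathcal W_f:G_{K_0}\to\mathrm{GL}_2(M_p).$$
They agree on an open subgroup, and $\mathcal W_f$ has pro-$p$ image. Let $\varpi$ be a uniformiser of $\mathcal O$.

**Lemma 3.2.** *(i) For each $m\geq1$ there is a finite étale cover $Y_m\to U$, geometrically connected over $K$, on which $\mathcal V/\varpi^m$ is isomorphic to the pullback of $\rho_f/\varpi^m$. It has real points at every real prime, and a $K_v$-point above $\mathrm{ev}_v(f)$ for every $v\mid p$.*

*(ii) For $v\mid p$, the restrictions of $\rho_f$ and $\mathcal W_f$ to $G_{K_v}$ are the fibres of $\mathcal V$ and $\mathcal W$ at $\mathrm{ev}_v(f)$. In particular, they are strongly irreducible.*

*(iii) At each prime not above $p$, inertia acts on $\rho_f$ and $\mathcal W_f$ through a finite group. This group is trivial for almost all primes.*

*Proof.* (i) By construction, $f$ lifts to an $F$-point of the finite étale $U$-scheme $\mathrm{Isom}(\rho_f/\varpi^m,\mathcal V/\varpi^m)$. Let $Y_m$ be the connected component containing this point. It is geometrically connected, as $K$ is algebraically closed in $F$. So its degree over $U$ is a power of $p$. This degree is odd, whence the real points. Applying $\mathrm{ev}_v$ to the $F$-point gives the $K_v$-point.

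(ii) For $\rho_f$ this follows from (i) by letting $m$ grow. The same argument applies to $\mathcal W_f$. Strong irreducibility follows from Proposition 2.2.

(iii) The first assertion follows from Proposition 1.2(i), and Proposition 2.1(iii) applied to $A_f$ and $\tilde w$. The second follows from the first, because the reduction modulo $p$ is finitely ramified and $1+pM_2(\mathcal O)$ is torsion free. ∎

**Lemma 3.3.** *(i) For $w\in\Sigma$, the representation $\mathcal W_f$ is unramified at $w$, and $\mathrm{tr}\,\mathcal W_f(\mathrm{Frob}_w)\in M$.*

*(ii) There exist a finite extension $K_1/K_0$ and a finite set $S$ of prime numbers with the following property. The conclusion of (i) holds for every prime $w$ of every finite extension of $K_1$, provided that $w$ is not above $S$ and $f$ is rational at $w$.*

*Proof.* (i) The abelian variety $A_f$ has good reduction at $\tilde w$. Its special fibre is the base change of an abelian variety $\overline A/\mathbb F_w$ with an action of $\mathbb Z[\zeta]$. The group $G_{\mathbb F_w}$ acts on $V_p\overline A$ through a pro-$p$ quotient. Since $\tilde w$ is $p$-henselian, its decomposition group surjects onto the group (1.1). So $\mathcal W_f$ is unramified at $w$, and $\mathcal W_f(\mathrm{Frob}_w)$ is the Frobenius endomorphism of $\overline A$. The $M_p$-linear trace of this endomorphism lies in $M$.

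(ii) Choose $K_1$ such that $A_f[p]$ is rational over $FK_1$. Let $Y$ be the smooth proper curve with function field $K_1(f,A_f[p])\subset FK_1$. Then $Y\to\mathbb P^1$ is a Galois $p$-cover. As the $p$-torsion is rational, Proposition 2.1(iii) shows that $A_f$ extends to an abelian scheme over $Y$. Choose $S\ni p$ such that $Y$, the Galois cover, the abelian scheme and the trivialisation of its $p$-torsion all extend away from $S$.

Let $w$ be as in the statement. The centre of $\tilde w$ on the model of $Y$ lies above a point of $\mathbb P^1(\mathbb F_w)$, so its degree over $\mathbb F_w$ is a power of $p$. This degree is $1$ by Proposition 1.2(ii). Now argue as in (i). ∎

### 3.2. Construction of an abelian variety

We use the following known results, in which $L$ is a totally real number field and $N/L$ is any given finite extension.

**(A)** Let $Y/L$ be smooth and geometrically connected, with real points at every real prime. Let nonempty open subsets of $Y(L_v)$ be given for $v\mid p$. Then $Y$ has a point over a finite totally real extension, linearly disjoint from $N$ and split above $p$, all of whose $p$-adic images lie in these subsets (cf. [Moret-Bailly]).

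**(B)** There is a finite solvable totally real extension of $L$, linearly disjoint from $N$, with prescribed Galois completions at finitely many finite primes (cf. [Clozel-Harris-Taylor], Lemma 4.1.2). For a strongly irreducible representation, modularity ascends and descends along solvable totally real extensions (cf. [Langlands]).

**(C)** Let $r$ be a two-dimensional, strongly irreducible representation of $G_L$ which occurs in an abelian variety. Assume $\det r=\epsilon\eta$, with $\eta$ totally even and $\eta^2=1$. Then $r$ becomes modular over a finite totally real extension which is linearly disjoint from $N$ and split above $p$.

This is Taylor's potential modularity theorem with prescribed splitting. One applies [Snowden], Theorem 8.2.1, and the modularity lifting theorem for Barsotti–Tate representations (cf. [Kisin1], [Snowden]), to an $\ell$-adic companion of $r$ with $\ell$ large.

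**(D)** Let $r$ be modular, with absolutely irreducible reduction, and attached to $\pi$. Then $r$ and $\pi$ are compatible with the local Langlands correspondence at all finite primes (cf. [Carayol], [Taylor], [Kisin2]). If some $\pi_v$ is supercuspidal, then $r$ occurs in the Jacobian of a Shimura curve (cf. [Carayol]).

**Proposition 3.4.** *The representation $\mathcal W_f$ occurs in an abelian variety over $K_0$.*

*Proof.* Let $v\mid p$ and $t\in\mathcal U_v$. Then $A_t$ acquires good reduction over $K_v(A_t[3])$. So the fibre $\mathcal V_t$ becomes Barsotti–Tate over an extension of $K_v$ of bounded degree, and there are only finitely many such extensions.

By (B) and Lemma 3.2(iii), we can thus choose a solvable totally real extension $K^*/K$ of even degree, linearly disjoint from $K_0$, with two properties. All these fibres become Barsotti–Tate over its $p$-adic completions, and $\rho_f|_{G_{K^*}}$ is unramified outside $p$.

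The representation $\rho_f|_{G_{K^*}}$ satisfies the hypotheses of Theorem 5.1. For the element $\gamma$ there, take any element of $G_{K^*(\mu_{p^\infty})}$ with $\chi_d(\gamma)=-1$. Let $C$ be the constant, and $\Gamma$ the compact $p$-adic Lie group, of that theorem. The Frattini subgroup of $\Gamma$ is open. Let $N/K$ be a finite Galois extension containing its fixed field, and hence $K^*$.

We construct a totally real extension $L/K$, linearly disjoint from $N$ and split above $p$, in three steps.

1. Apply (A) to $Y_C$. This gives a point $t\in U(L)$, with $p$-adic images in the sets $\mathcal U_v$, such that $\rho'=\mathcal V_t$ is congruent to $\rho_f$ modulo $\varpi^C$.
2. Enlarge $L$ so that $\rho'$ is unramified outside $p$ (cf. (B) and Proposition 2.1(iii)).
3. The representation $\rho'$ is strongly irreducible by Proposition 2.2, and occurs in an abelian variety by Proposition 2.4(i). By (C), enlarge $L$ so that $\rho'$ is modular.

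The field $LK^*$ is admissible in the sense of §5, and $\rho'$ is modular over it by (B). By Theorem 5.1, $\rho_f$ is modular over $LK^*$. By (B), it is modular over $L$. The associated automorphic representation is supercuspidal above $p$, by Lemma 3.2(ii) and (D). So $\rho_f|_{G_L}$ occurs in an abelian variety, and hence so does $\mathcal W_f$. ∎

### 3.3. The field of traces

**Proposition 3.5.** *There is an abelian variety $B/K_0$, with an action of $M$ up to isogeny, such that $V_pB\simeq\mathcal W_f^{\,n}$ as $M_p[G_{K_0}]$-modules for some $n\ge1$.*

*Proof.* Let $B_0/K_0$ be a simple abelian variety in which $\mathcal W_f$ occurs, and let $H$ be the centre of $\mathrm{End}(B_0)\otimes\mathbb Q$. By Faltings's theorem, the irreducible constituents of $V_pB_0\otimes\overline{\mathbb Q}_p$ are pairwise nonisomorphic two-dimensional representations $r_\sigma$, indexed by the embeddings $\sigma$ of $H$. We view $H\subset\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$ in such a way that $r_{\rm id}=\mathcal W_f$.

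At a prime $w\nmid p$, the monodromy operator of $B_0$ vanishes on one constituent by Lemma 3.2(iii), hence on all. So $B_0$ has potentially good reduction at $w$, and the Weil group acts through $H$-linear quasi-isogenies of the special fibre (cf. [Serre-Tate]). For $g$ in this Weil group, it follows that
$$\mathrm{tr}\,r_\sigma(g)=\sigma(\mathrm{tr}\,\mathcal W_f(g)),\qquad \det r_\sigma(g)=\sigma(\det\mathcal W_f(g)).\tag{3.1}$$

Fix $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/M)$, and set $r=r_\sigma$. We show that $r\simeq\mathcal W_f$. The determinants agree, by (3.1) and Proposition 2.4.

*Step 1. The traces agree on an open subgroup.* Let $K_1$ and $S$ be as in Lemma 3.3(ii), and choose a finite extension $L/K_1$ such that $r(G_L)$ is pro-$p$. Suppose that the traces of some $g\in G_L$ on $r$ and on $\mathcal W_f$ are incongruent modulo $p^m$. Choose lattices, and let $N/L$ be the $p$-extension cut out by the two representations modulo $p^m$.

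Proposition 1.3 gives a prime $w$ of a finite extension of $L$, not above $S$ and at which $f$ is rational, such that $g$ is a power of $\mathrm{Frob}_w$ in $\mathrm{Gal}(N/L)$. By Lemma 3.3(ii) and (3.1), $\mathrm{Frob}_w$ has the same characteristic polynomial on $r$ and on $\mathcal W_f$. So do its powers, which is a contradiction.

*Step 2. Removal of a twist.* By Step 1 and strong irreducibility, $r\simeq\mathcal W_f\otimes\chi$ for a character $\chi$. Comparing determinants, $\chi^2=1$. Every trace of $\mathcal W_f$ is congruent to $2$ modulo $\lambda$, and so is nonzero. Hence $\chi(g)=1$ whenever $g$ is as in (3.1) and $\mathrm{tr}\,\mathcal W_f(g)\in M$.

This applies to inertia elements at $w\nmid p$. Indeed, their eigenvalues are roots of unity of $p$-power order and of degree at most $2$ over $M_p$, hence lie in $\mu_p$. So $\chi$ is unramified outside $p$. It also applies to $\mathrm{Frob}_w$ for $w\in\Sigma$, by Lemma 3.3(i). By the choice of $\Sigma$, we get $\chi=1$.

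Thus every $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/M)$ fixes $H$, i.e. $H\subset M$. Take $B=B_0\otimes_HM$. ∎

### 3.4. End of the proof

Fix $v\mid p$, and embed $\overline K$ in $\overline K_v$ compatibly with $K_v^h\subset K_v$. Then $K_0\subset K_v^h$. We show that $\mathrm{ev}_v(F)\subset K_0\cup\{\infty\}$.

Let $f_0\in F\setminus K$, take $f_1$ as in Lemma 3.1, and set $t_1=\mathrm{ev}_v(f_1)\in K_v$. It suffices to prove that $t_1\in K_0$. For $(a,b)$ as in that lemma, set $f=a+bf_1$ and $t=a+bt_1$. Let $B/K_0$ be given by Proposition 3.5. By Lemma 3.2(ii) and Proposition 2.3,
$$A_t^n\ \text{ is isogenous to }\ B\ \text{ over }\overline K_v.\tag{3.2}$$
In particular $A_t$, over $\overline K_v$, can be defined over $\overline K$. The family is not isotrivial, by Proposition 2.1(iv). Hence $t$, and so $t_1$, lies in $\overline K$, and (3.2) holds over $\overline K$.

Suppose that $\sigma t_1\ne t_1$ for some $\sigma\in G_{K_0}$. Since $B$ is defined over $K_0$, (3.2) shows that
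$$A_{a+bt_1}\quad\text{and}\quad A_{a+b\sigma t_1}$$
are isogenous over $\overline K$, for every $(a,b)$ in our open set.

On the other hand, $(a,b)\mapsto(a+bt_1,a+b\sigma t_1)$ is an automorphism of $\mathbb A^2_{\overline K}$. So the product of these two families has geometric monodromy group $\Gamma_0\times\Gamma_0$, where $\Gamma_0$ is the infinite geometric monodromy group of $\mathcal W$. Fix a number field of definition for the product family. For all $(a,b)\in K^2$ outside a thin set, the Galois image of the fibre is the whole arithmetic monodromy group (cf. [Serre], §10.6). The complement of a thin set meets our open set.

For such $(a,b)$, every open subgroup of the Galois group has an element which acts nontrivially on the first Tate module and trivially on the second. This contradicts the existence of an isogeny.

Thus $t_1\in K_0$. It follows that $\mathrm{ev}_v$ restricts to a $K_0$-rational place of the constant extension $FK_0$. By Proposition 1.1(ii), Theorem 2 is proved. ∎

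## §4. Proof of Theorem 1 and Corollary 3

Let $X$ be a proper, geometrically integral $K$-variety. Let $\Omega$ be a Galois extension of $K(X)$ which contains $\overline K$ and has no cyclic extension of degree $p$; for example $\Omega=\Omega_X$. Let $s$ be a section of $\mathrm{Gal}(\Omega/K(X))\to G_K$, and $F$ the fixed field of $s(G_K)$. Then $F\cap\overline K=K$ and $F\overline K=\Omega$, so $F/K$ satisfies $(\ast_p)$.

By Theorem 2, $F$ has a $K$-rational place. Its centre on $X$ is a point $x\in X(K)$, which proves Corollary 3(i). The corresponding valuation extends uniquely to $F\overline K=\Omega$, so $s(G_K)$ lies in the decomposition group of the extension.

If $X$ is a curve, this is a decomposition group above $x$. Conversely, suppose that $s(G_K)$ fixes a prime of $\Omega$ above a closed point $x'$. This prime has residue field $\overline K$, with the natural action of $G_K$, and so restricts to a $K$-rational place of $F$. The uniqueness in Theorem 2 gives $x'=x$. This proves Theorem 1 and Corollary 3(ii). ∎

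## §5. Appendix. Modularity by approximation

This section is independent of the preceding ones. We follow the method of [Thorne]. Let $E/\mathbb Q_p$ be finite, with ring of integers $\mathcal O$ and uniformiser $\varpi$. Let $K^*$ be a totally real number field, and $\eta$ a totally even character of $G_{K^*}$ with $\eta^2=1$. Let $\rho:G_{K^*}\to\mathrm{GL}_2(\mathcal O)$ satisfy the following.

(a) $\det\rho=\epsilon\eta$, and $\rho$ is unramified outside $p$ and Barsotti–Tate above $p$.

(b) $\rho$ is strongly irreducible, and its reduction $\overline\rho$ is absolutely irreducible.

(c) For some $\gamma\in G_{K^*(\mu_{p^\infty})}$, the matrix $\overline\rho(\gamma)$ has two distinct eigenvalues in $\mathcal O/\varpi$.

Let $\Gamma$ be the image of $(\rho,\epsilon)$. Call a finite totally real extension $L/K^*$ *admissible* if $[L:\mathbb Q]$ is even, the primes above $p$ split completely in $L/K^*$, and $G_L\to\Gamma$ is surjective.

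**Theorem 5.1.** *There is an integer $C\geq1$ with the following property. Let $L$ be admissible, and let $\rho':G_L\to\mathrm{GL}_2(\mathcal O)$ be a modular representation which satisfies (a) and is congruent to $\rho|_{G_L}$ modulo $\varpi^C$. Then $\rho|_{G_L}$ is modular.*

The point is that $C$ does not depend on $L$.

For a finite set $Q$ of primes of $L$ not above $p$, let $R_Q$ be the universal ring for deformations of $\overline\rho|_{G_L}$ which have determinant $\epsilon\eta$, are unramified outside $p$ and $Q$, and are flat above $p$. Here flat means that all finite quotients come from finite flat group schemes.

An $\mathcal O$-point of a complete Noetherian local $\mathcal O$-algebra, with kernel $\mathfrak p$, is said to be *of type $(q,c)$* if $\varpi^c(\mathfrak p/\mathfrak p^2)$ is generated by $q$ elements. This depends only on the module of continuous differentials tensored with $\mathcal O/\varpi^{c+1}$. Hence it depends only on the point modulo $\varpi^{c+1}$, and on the algebra modulo the $(c+2)$-th power of its maximal ideal.

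**Proposition 5.2.** *There is an integer $c\geq 0$ such that, for every admissible $L$, there is an integer $q\geq 0$ with the following property. For every $N\geq1$ there is a set $Q$ of $q$ primes of $L$ such that:*

*(i) for $w\in Q$, one has $|\mathbb F_w|\equiv1\bmod p^N$, and $\overline\rho(\mathrm{Frob}_w)$ is conjugate to $\overline\rho(\gamma)$;*

*(ii) the point $\rho$ of $R_Q$ is of type $(q,c)$.*

*Proof.* Set $V=\mathrm{ad}^0\rho\otimes E$, $Z=\mathrm{ad}^0\rho\otimes E/\mathcal O$, and $Z_n=Z[\varpi^n]$. The modules $Z_n$ are self-dual, and $V$ is absolutely irreducible by (b). By (c), $Z$ is the direct sum of $Z^\gamma\simeq E/\mathcal O$ and a submodule on which $\gamma-1$ is invertible. Write $\mathrm{pr}:Z\to Z^\gamma$ for the projection.

*Step 1. Constants independent of $L$.* The Lie algebra of $\rho(G_{K^*})$ is reductive, and the trace does not vanish on it. By (b), its centre consists of scalars. So $\Gamma$ has a central element $z$ which acts trivially on $Z$ and has $\epsilon(z)\neq1$. Then $\epsilon(z)-1$ kills $H^1(\Gamma,Z_n(1))$ for all $n$, and it kills $H^0(\Gamma,Z(1))$. Let $c_2$ be the length of the latter group.

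The largest $\Gamma$-stable submodule $Z'$ of $\ker(\mathrm{pr})$ is finite, as $V$ is irreducible. Choose $c_1\geq1$ such that $\varpi^{c_1}$ is the product of $\epsilon(z)-1$ and an element of $\mathcal O$ which kills $Z'$.

For $v\mid p$, let $\mathcal L_v\subset H^1(L_v,Z)$ be the image of the Bloch–Kato subspace $H^1_f(L_v,V)$. Let $H^1_{\rm fl}(L_v,Z)$ be the submodule of classes whose first-order deformation is flat. A lattice all of whose finite quotients are flat comes from a $p$-divisible group (cf. [Raynaud], Proposition 2.3.1), and so is crystalline. Therefore the maximal divisible submodule of $H^1_{\rm fl}(L_v,Z)$ lies in $\mathcal L_v$. As $L_v$ is a completion of $K^*$, there is a $c_3$ independent of $L$ with
$$\varpi^{c_3}H^1_{\rm fl}(L_v,Z)\subset\mathcal L_v.$$
Set $m=c_1+c_2+1$ and $c=m+c_3$.

*Step 2. Choice of $Q$.* Let $G$ be the Galois group of the maximal extension of $L$ unramified outside $p\infty$. Let $\xi_1,\dots,\xi_q$ be the elements of the finite group $H^1(G,Z_m(1))$ which are not killed by $\varpi^{c_1}$.

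For each $i$ there is $\gamma_i\in G$, with the same image as $\gamma$ in $\Gamma$, such that $\mathrm{pr}\,\xi_i(\gamma_i)\ne0$. Otherwise $\xi_i$ would map $\ker(G\to\Gamma)$ into $Z'$, and the inflation–restriction sequence would give $\varpi^{c_1}\xi_i=0$.

By Chebotarev's theorem, choose distinct primes $w_i$ with $\mathrm{Frob}_{w_i}$ so close to $\gamma_i$ that (i) holds, that both elements act in the same way on $Z_m$ and $Z_m(1)$, and that $\xi_i$ takes the same value on them. Set $Q=\{w_1,\dots,w_q\}$.

*Step 3. The dual Selmer groups.* For $n\le m$, let $X_n\subset H^1(G,Z_n(1))$ consist of the classes which are trivial at the primes of $Q$, and whose image in $H^1(L_v,Z(1))$ comes from $H^1_f(L_v,V(1))$ for every $v\mid p$. Write $x_n$ for its length. By Step 2, $\varpi^{c_1}X_m=0$.

Let $j:H^1(G,Z_{c_1}(1))\to H^1(G,Z_m(1))$ be the natural map. Then $X_m$ lies in the sum of $\mathrm{Im}(j)$ and the kernel of $H^1(G,Z_m(1))\to H^1(G,Z(1))$. This kernel has length at most $c_2$. Moreover $j^{-1}(X_m)=X_{c_1}$, because at $w\in Q$ the induced map on unramified cohomology is the inclusion $Z_{c_1}^\gamma\subset Z_m^\gamma$.

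Hence $x_m\le x_{c_1}+c_2$. As $m-c_1>c_2$, there is an $n$ with $c_1\le n<m$ and $x_{n+1}\le x_n$.

*Step 4. The Selmer group.* Let $\mathrm{Sel}\subset H^1(L,Z)$ consist of the classes which are unramified outside $p$ and $Q$ and lie in $\mathcal L_v$ for $v\mid p$. Since $H^0(L,Z)=0$, for $i\le m$ the group $\mathrm{Sel}[\varpi^i]$ is a Selmer group of $Z_i$, with dual Selmer group $X_i$. Write $s_i$ for its length.

We apply the Greenberg–Wiles formula. At $v\mid p$, the module $\mathcal L_v$ is divisible of corank $\dim H^0(L_v,V)+[L_v:\mathbb Q_p]$, so the local term is exactly $i[L_v:\mathbb Q_p]$. Each real prime contributes $-i$, and each prime of $Q$ contributes $i$. Thus
$$s_i=x_i+iq-\mathrm{length}\,H^0(L,Z_i(1)).$$
For the $n$ of Step 3, this gives
$$\dim_{\mathcal O/\varpi}(\varpi^n\mathrm{Sel})[\varpi]=s_{n+1}-s_n\le q.$$

Let $\mathfrak p\subset R_Q$ be the kernel of the point $\rho$. The Pontryagin dual of $\mathfrak p/\mathfrak p^2$ is the analogue of $\mathrm{Sel}$ with local conditions $H^1_{\rm fl}$. By Step 1, multiplication by $\varpi^{c_3}$ carries it into $\mathrm{Sel}$. Hence $\varpi^{n+c_3}(\mathfrak p/\mathfrak p^2)$ is generated by $q$ elements, which proves (ii). ∎

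The following is a form of Thorne's application of Hensel's lemma (cf. [Thorne], §2.2).

**Lemma 5.3.** *Let $R$ be a complete Noetherian local $\mathcal O$-algebra, and $\mathfrak p,\mathfrak p'$ the kernels of two $\mathcal O$-points which are congruent modulo $\varpi^{c+1}$ and of type $(q,c)$. Let $\mathfrak q\subset\mathfrak p'$ be a prime ideal with $\dim R/\mathfrak q=q+1$. Then $\mathfrak q\subset\mathfrak p$.*

*Proof.* Write $R=\mathcal O[[X_1,\dots,X_g]]/I$ with $\mathfrak p'=(X_1,\dots,X_g)$. After a linear change of variables, $I$ contains elements
$$f_j=\varpi^cX_j+(\text{terms of degree}\geq2),\qquad q<j\le g.$$
Substituting $X=\varpi^cY$ gives $f_j=\varpi^{2c}f_j^*$, where $f_j^*\in\mathcal O[[Y]]$ has linear term $Y_j$. We obtain a homomorphism
$$\Psi:\mathcal O[[X]]\to\mathcal O[[Y]]/(f_j^*)\simeq\mathcal O[[Y_1,\dots,Y_q]].$$
The point $\mathfrak p$ factors through $\Psi$, by the congruence assumption.

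The completed local ring of $R/\mathfrak q$ at $\mathfrak p'$ has dimension $q$. It is a quotient of the $q$-dimensional domain $E[[X]]/(f_j)\simeq E[[Y_1,\dots,Y_q]]$, and so is equal to it. Hence $\Psi$ kills the inverse image of $\mathfrak q$, and $\mathfrak q\subset\mathfrak p$. ∎

*Proof of Theorem 5.1.* Take $C=c+1$, with $c$ as in Proposition 5.2. Let $L$ and $\rho'$ be given, and let $q$ be as in that proposition.

We use the usual Taylor–Wiles modules (cf. [Kisin1], §3, and [Khare-Wintenberger], §7). Let $D$ be the quaternion algebra over $L$ ramified exactly at the real primes. Let $H_\emptyset$ be the module of $\mathcal O$-valued automorphic forms on $D^\times$ of weight $2$, level $1$ and central character $\eta$, localised at $\overline\rho$. By the Jacquet–Langlands correspondence and local-global compatibility, it is an $R_\emptyset$-module, and an $\mathcal O$-point of $R_\emptyset$ lies in its support if and only if it is modular.

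Given $N$, choose $Q=Q_N$ as in Proposition 5.2, with the numbers $|\mathbb F_w|-1$ divisible by a sufficiently high power of $p$. Let $\Delta_N\simeq(\mathbb Z/p^N)^q$ be the maximal quotient of $\prod_{w\in Q}\mathbb F_w^\times$ of exponent dividing $p^N$. At the primes of $Q$, take as level the kernel of the map from the product of the Iwahori subgroups to $\Delta_N$ given by the ratios of the diagonal entries. Localise at $\overline\rho$ and at one residual Frobenius eigenvalue for each $w\in Q$. Call the resulting $R_Q$-module $H_N$.

The isotropy groups of the relevant double c 
osets have order bounded independently of $Q$. By our choice of $Q$, they therefore map trivially to $\Delta_N$, and $H_N$ is free over $\mathcal O[\Delta_N]$. The residual eigenvalues at $w$ are distinct and $|\mathbb F_w|\equiv1\bmod p$, so the $\Delta_N$-coinvariants of $H_N$ are isomorphic to $H_\emptyset$.

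For the same reason, every deformation is a sum of two characters at $w$. Restricting one of them to inertia makes $R_Q$ an algebra over $\Lambda=\mathcal O[[\mathbb Z_p^q]]$, compatibly with the action of $\Delta_N$ on $H_N$. If $\mathfrak a\subset\Lambda$ is the augmentation ideal, then $R_Q/\mathfrak aR_Q=R_\emptyset$. In particular, the number of generators of $R_Q$ is bounded independently of $N$. None of these facts requires $\overline\rho$ to be irreducible over $L(\mu_p)$.

The diagonal argument now produces a complete Noetherian local $\Lambda$-algebra $R_\infty$, a surjection $R_\infty/\mathfrak aR_\infty\to R_\emptyset$, and an $R_\infty$-module $H_\infty$, such that:

- $H_\infty$ is finite free over $\Lambda$, and $H_\infty/\mathfrak aH_\infty\simeq H_\emptyset$ as $R_\infty$-modules;
- modulo any given power of the maximal ideal, $R_\infty\to R_\emptyset$ is isomorphic to $R_{Q_N}\to R_\emptyset$ for some $N$.

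Let $\mathfrak p,\mathfrak p'\subset R_\infty$ correspond to $\rho,\rho'$. By the second property and Proposition 5.2, both points are of type $(q,c)$. By the first, $H_\infty$ is Cohen–Macaulay of dimension $q+1$, and $\mathfrak p'$ lies in its support. So $\mathfrak p'$ contains a prime $\mathfrak q$ in the support with $\dim R_\infty/\mathfrak q=q+1$.

By Lemma 5.3, $\mathfrak p$ lies in the support of $H_\infty$. As $\mathfrak p\supset\mathfrak aR_\infty$, it lies in the support of $H_\emptyset$. Thus $\rho|_{G_L}$ is modular. ∎

## References

[Abramovich-Corti-Vistoli] Abramovich, D., Corti, A. and Vistoli, A., Twisted bundles and admissible covers, Comm. Algebra 31 (2003).

[Alpöge] Alpöge, L., Modularity and effective Mordell I, preprint (2021).

[Aoki-Shioda] Aoki, N. and Shioda, T., Generators of the Néron–Severi group of a Fermat surface, Arithmetic and Geometry I, Progr. Math. 35, 1983.

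[Bresciani] Bresciani, G., On the birational section conjecture with strong birationality assumptions, Invent. Math. 235 (2024).

[Carayol] Carayol, H., Sur les représentations $\ell$-adiques associées aux formes modulaires de Hilbert, Ann. Sci. École Norm. Sup. 19 (1986).

[Clozel-Harris-Taylor] Clozel, L., Harris, M. and Taylor, R., Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, Publ. Math. IHÉS 108 (2008).

[Coleman-McCallum] Coleman, R. and McCallum, W., Stable reduction of Fermat curves and Jacobi sum Hecke characters, J. Reine Angew. Math. 385 (1988).

[Engler-Koenigsmann] Engler, A. J. and Koenigsmann, J., Abelian subgroups of pro-$p$ Galois groups, Trans. Amer. Math. Soc. 350 (1998).

[Helm-Voloch] Helm, D. and Voloch, J. F., Finite descent obstruction on curves and modularity, Bull. London Math. Soc. 43 (2011).

[Hoshi1] Hoshi, Y., Existence of nongeometric pro-$p$ Galois sections of hyperbolic curves, Publ. RIMS 46 (2010).

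[Hoshi2] Hoshi, Y., Conditional results on the birational section conjecture over small number fields, Automorphic Forms and Galois Representations, vol. 2, Cambridge Univ. Press, 2014.

[Khare-Wintenberger] Khare, C. and Wintenberger, J.-P., Serre's modularity conjecture (II), Invent. Math. 178 (2009).

[Kisin1] Kisin, M., Moduli of finite flat group schemes, and modularity, Ann. of Math. 170 (2009).

[Kisin2] Kisin, M., Potentially semi-stable deformation rings, J. Amer. Math. Soc. 21 (2008).

[Koenigsmann] Koenigsmann, J., On the "section conjecture" in anabelian geometry, J. Reine Angew. Math. 588 (2005).

[Langlands] Langlands, R. P., Base change for GL(2), Ann. of Math. Studies 96, 1980.

[Moret-Bailly] Moret-Bailly, L., Groupes de Picard et problèmes de Skolem II, Ann. Sci. École Norm. Sup. 22 (1989).

[Patrikis-Voloch-Zarhin] Patrikis, S., Voloch, J. F. and Zarhin, Yu., Anabelian geometry and descent obstructions on moduli spaces, Algebra Number Theory 10 (2016).

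[Pop1] Pop, F., On the birational $p$-adic section conjecture, Compos. Math. 146 (2010).

[Pop2] Pop, F., The $\mathbb Z/p$ metabelian birational $p$-adic section conjecture for varieties, Compos. Math. 153 (2017).

[Raynaud] Raynaud, M., Schémas en groupes de type $(p,\dots,p)$, Bull. Soc. Math. France 102 (1974).

[Serre] Serre, J.-P., Lectures on the Mordell–Weil theorem, Vieweg, 1989.

[Serre-Tate] Serre, J.-P. and Tate, J., Good reduction of abelian varieties, Ann. of Math. 88 (1968).

[Snowden] Snowden, A., On two dimensional weight two odd representations of totally real fields, arXiv:0905.4266.

[Steklov] Steklov, B., A $\mathrm{GL}_2$-characterization of the birational section conjecture over $\mathbb Q$, arXiv:2612.15698.

[Stix] Stix, J., On the birational section conjecture with local conditions, Invent. Math. 199 (2015).

[Stoll] Stoll, M., Finite descent obstructions and rational points on curves, Algebra Number Theory 1 (2007).

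[Taylor] Taylor, R., On Galois representations associated to Hilbert modular forms, Invent. Math. 98 (1989).

[Thorne] Thorne, J. A., Towards the Fontaine–Mazur conjecture for $\mathrm{GL}_2$, arXiv:2608.07186.

[Waterhouse-Milne] Waterhouse, W. C. and Milne, J. S., Abelian varieties over finite fields, Proc. Sympos. Pure Math. 20, 1971.
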